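\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title[Sharp well-posedness for the Gross-Pitaevskii equation]
{Sharp well-posedness and conserved energies for the one dimensional
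Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gross-Pitaevskii equation and the complex modified Korteweg-de Vries
equation on the line are shown to be globally well-posed in the energy spaces
$X^s$ of Koch and Liao for every $s>-\frac12$. The previously known ranges were
$s\ge0$ and $s>\frac34$ respectively, and both flows are discontinuous for
$s\le-\frac12$. For $-\frac12<s\le1$ the result holds for every equation of the
Gross-Pitaevskii hierarchy. We also construct conserved energies which control
the $X^s$ regularity for all times, down to $s>-\frac12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\partial_tq+\partial_{xx}q=2q(|q|^2-1),\qquad q:\R\times\R\to\C,
\end{equation}
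a standard model for Bose-Einstein condensates and for dark pulses in optics.
A time-dependent phase turns \eqref{GP} into the defocusing cubic Schr\"odinger
equation (NLS). What sets it apart is that $|q|$ is close to $1$ at infinity,
while the phase of $q$ need not have a limit there.

The Hamiltonian of \eqref{GP} is the Ginzburg-Landau energy
\[
\cE_{GL}(q)=\frac12\int_\R\bigl((|q|^2-1)^2+|q'|^2\bigr)\,dx .
\]
Global solutions of finite energy go back to Zhidkov \cite{Zhidkov}, and to
G\'erard \cite{Gerard} in dimensions two and three. Koch and Liao \cite{KL1}
introduced, for $s\ge0$, the spaces
\[
X^s=\{q\in H^s_{\rm loc}(\R):\ |q|^2-1,\ q'\in H^{s-1}(\R)\}/\mathbb S^1
\]
with the metric
\begin{equation}\label{ds}
d^s(p,q)=\Bigl(\int_\R\inf_{|\vartheta|=1}
\|\sech(\cdot-y)(\vartheta p-q)\|_{H^s}^2\,dy\Bigr)^{1/2}.
\end{equation}
They proved that \eqref{GP} is globally well-posed in $X^s$ for $s>\frac12$
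\cite[Theorem 1.2]{KL1}, and later for $s\ge0$ \cite[Theorem 1.5]{KL2}. For the
complex modified Korteweg-de Vries equation
\begin{equation}\label{mKdV}
\partial_tq+\partial_{xxx}q=6|q|^2\partial_xq
\end{equation}
they obtained the same for $s>\frac34$ \cite[Theorem 1.4]{KL1}. To our knowledge
these ranges have not been extended since. On the zero background,
Harrop-Griffiths, Killip and Vi\c san \cite{HKV} used commuting flows and local
smoothing to reach the optimal range $H^s(\R)$, $s>-\frac12$, for NLS and
\eqref{mKdV}. Our aim is to reach the optimal range in the spaces $X^s$.

\smallbreak

For $s<0$ the square $|q|^2$ has no meaning, but \eqref{ds} does. So we put
\begin{equation}\label{Xs}
\cX^s=\{q\in H^s_{\rm loc}(\R):\ d^s(q,1)<\infty\},\qquad X^s=\cX^s/\mathbb S^1 .
\end{equation}
For $s\ge0$ this is the space above, by \cite[Lemma 6.1]{KL1}. A set in $\cX^s$ is
\emph{bounded} if $d^s(\cdot,1)$ is bounded on it. We write $q_n\wto q$, and speak
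of \emph{weak convergence}, if $(q_n)$ is bounded and $q_n\to q$ as distributions.
The role of $|q|^2$ will be played by $|R_\kappa q|^2$, where
\[
R_\kappa q=\kappa(\kappa+\partial_x)^{-1}q
=\kappa\int_0^\infty e^{-\kappa y}q(\cdot-y)\,dy,\qquad\kappa\ge2 .
\]
Section \ref{sec:metric} contains the proof of the following facts, which have
counterparts for $s\ge0$ in \cite{KL1,KL2}.

\begin{thm}\label{thm:metric}
Let $-\frac12<s\le1$, $\kappa\ge2$ and $q\in\cX^s$.
\begin{enumerate}[(i)]
\item One can write $q=e^{i\varphi}+b$ with $\varphi$ real and
$\|\varphi'\|_{L^2}+\|b\|_{H^s}\lesssim d^s(q,1)$.
\item Bounded sequences in $\cX^s$ have weakly convergent subsequences, and
$d^s(\cdot,q)$ is lower semicontinuous under weak convergence. If
$d^s(q_n,q)\to0$, then $\vartheta_nq_n\wto q$ for suitable
$\vartheta_n\in\mathbb S^1$.
\item We have
$d^s(q,1)\lesssim_\kappa\|q'\|_{H^{s-1}}+\||R_\kappa q|^2-1\|_{L^2}$.
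If $q_n\wto q$, then $d^s(q_n,q)\to0$ if and only if
\begin{equation}\label{crit}
\|q_n'-q'\|_{H^{s-1}}+\bigl\||R_\kappa q_n|^2-|R_\kappa q|^2\bigr\|_{L^2}\to0 .
\end{equation}
\item The space $(X^s,d^s)$ is complete. There are $q_n\in1+C_0^\infty(\R)$ with
$q_n\wto q$ and $d^s(q_n,q)\to0$.
\end{enumerate}
\end{thm}

As in \cite{HKV} and \cite[Theorem 1.4]{KL1}, rough solutions are understood as
limits of smooth ones.

\begin{defi}[Well-posedness]\label{def:wp}
An equation is globally well-posed in $X^s$ if its solution map
$(t,q_0)\mapsto S_tq_0$, defined for $q_0\in1+\mathcal S(\R)$, extends to a
continuous map $\R\times X^s\to X^s$.
\end{defi}

The extension is unique by density, and it is continuous as a map from $X^s$ to
$C([-t_0,t_0];X^s)$ for every $t_0>0$. Our main result is the following.

\begin{thm}\label{thm:gwp}
The equations \eqref{GP} and \eqref{mKdV} are globally well-posed in $X^s$ for
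every $s>-\frac12$.

This fails for both equations if $s\le-\frac12$: there are then
$q_n\in1+C_0^\infty(\R)$ and $t_n\to0$ such that $d^s(q_n,1)\to0$ and
$\liminf d^s(S_{t_n}q_n,1)>0$.
\end{thm}

\smallbreak

The proof of well-posedness uses very little about the two equations beyond their
Lax pairs. By Zakharov and Shabat \cite{ZS}, \eqref{GP} is the compatibility
condition
\begin{equation}\label{ZC}
U_t-B_x+UB-BU=0
\end{equation}
of the systems $u_x=Uu$ and $u_t=Bu$, where
\[
U=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix},\qquad
B=\begin{pmatrix}-i(2\lambda^2+|q|^2-1)&2\lambda q+iq_x\\
2\lambda\bar q-i\bar q_x&i(2\lambda^2+|q|^2-1)\end{pmatrix}.
\]
As the class of smooth data we take
\[
\cQ=\{q_\infty+v:\ q_\infty\in\mathbb S^1,\ v\in\cW\},\qquad
\cW=\{v:\ v,\ xv\in H^k(\R)\text{ for all }k\}.
\]

\begin{defi}[Lax flows]\label{def:Lax}
A Lax flow is a group $(S_t)_{t\in\R}$ of maps of $\cQ$, commuting with
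translations and constant phases, such that $S_tq-q_\infty\in C^1(\R;\cW)$ and
$S_tq$ satisfies \eqref{ZC} for all $q\in\cQ$. Here $B$ may be any fixed
traceless matrix whose entries are polynomials in $\lambda$, $q$, $\bar q$ and the
$x$-derivatives of $q,\bar q$, provided that
\begin{itemize}
\item $B(\bar\lambda)=J\ov{B(\lambda)}J$, where
$J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$;
\item there is a polynomial $P$ with $B=P(\lambda)U$ whenever $q$ is a constant of
modulus one.
\end{itemize}
\end{defi}

The equations $({\rm GP}_n)$, $n\ge2$, of the Gross-Pitaevskii hierarchy are
linear combinations of flows of the NLS hierarchy for which the constants of
modulus one are stationary, see \cite{LW}. They have a representation \eqref{ZC}
of this kind \cite{FT}. Liao and Wegner \cite[Theorem 1.2]{LW} proved their global
well-posedness in weighted Sobolev spaces of high order. In particular, each
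$q_0\in1+\cW$ generates a unique solution in $1+C(\R;\cW)$. Hence every
$({\rm GP}_n)$ defines a Lax flow. This includes \eqref{GP}, with $P=2\lambda$,
and, after passing to a moving frame, \eqref{mKdV}, with $P=4\lambda^2+2$.

\begin{thm}\label{thm:hier}
Let $-\frac12<s\le1$. Every Lax flow, and in particular every equation of the
Gross-Pitaevskii hierarchy, is globally well-posed in $X^s$. The orbit of a
bounded set is bounded, uniformly in $t\in\R$.
\end{thm}

The uniform bounds come from conserved energies. Following Koch and Tataru
\cite{KT}, Killip, Vi\c san and Zhang \cite{KVZ}, and \cite{KL1,KL2}, we build
them from the transmission coefficient. In \cite{KL1,KL2} the mass
$\int(|q|^2-1)\,dx$ is subtracted from its logarithm, and the result is comparable
to a norm at the level $s=0$. We cancel the mass between two values of the
spectral parameter instead, and sum over dyadic scales as in \cite{KVZ}.
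For $-\frac12<s<1$ and $\tau\ge2$ we set
\begin{equation}\label{N}
\begin{split}
N^s_\tau(q)^2&=\sum_{\kappa\in\{\tau,2\tau,4\tau,\dots\}}\kappa^{2s}
\Bigl(\|R_{2\kappa}q-R_\kappa q\|_{L^2}^2
+\frac1{4\kappa^2}\bigl\||R_\kappa q|^2-1\bigr\|_{L^2}^2\Bigr),\\
\delta_\tau(q)&=\tau^{-1}+\bigl(\tau^{-\frac12-s}N^s_\tau(q)\bigr)^{1/2}.
\end{split}
\end{equation}
By Lemma \ref{lem:N} below, $N^s_\tau$ and $d^s(\cdot,1)$ have the same bounded
sets, and $\delta_\tau\to0$ as $\tau\to\infty$, uniformly on such sets.

\begin{thm}\label{thm:energy}
Let $-\frac12<s<1$. There are constants $\delta_0,C>0$, depending only on $s$, and
continuous functionals $\cF^s_\tau$, $\tau\ge2$, on the open sets
$\{\delta_\tau<\delta_0\}\subset X^s$, such that
\begin{equation}\label{equiv}
|\cF^s_\tau(q)-N^s_\tau(q)^2|\le C\delta_\tau(q)N^s_\tau(q)^2 .
\end{equation}
If $\delta_\tau(q)<\delta_0/4$, then for every Lax flow and all $t\in\R$
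\begin{equation}\label{cons}
\cF^s_\tau(S_tq)=\cF^s_\tau(q),\qquad N^s_\tau(S_tq)\le2N^s_\tau(q).
\end{equation}
\end{thm}

\begin{rmk}
\begin{enumerate}[1)]
\item Where the solutions of \cite{KL1,KL2} exist, they agree with ours, by
density. We make no claim that the nonlinearities are defined as distributions at
the lowest regularities, and we do not treat the higher flows for $s>1$.

\item The main step is to show that smooth solutions with convergent data have
only one limit point. No dispersive estimate is used for this. We prove that the
transfer matrices of $u_t=Bu$ form a normal family of entire functions of
$\lambda$, and compare two limits by the Phragm\'en-Lindel\"of principle. The
comparison is modelled on Bennewitz's proof of the Borg-Marchenko theorem
\cite{Ben}. Transfer matrices in time have also been compared by Zhang
\cite{Zhang}, see also \cite{KWXZ}, to prove uniqueness of classical solutions
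with bounded derivatives. In that setting $B$ is bounded, whereas here we have no
bound on $B$ at all. The substitute is Proposition \ref{prop:A}.

\item Lemma \ref{lem:id} is a form of the Lagrange identity. Klaus \cite{Klaus}
paired Riccati equations at several spectral heights in the same way, to find
nonnegative densities for NLS with bounded data. Our combination is chosen so that
it vanishes to second order on the constants of modulus one.
\end{enumerate}
\end{rmk}

The plan of the paper is as follows.
\begin{itemize}
\item Section \ref{sec:T} recalls the Jost solutions and draws two consequences of
the Riccati equation.
\item Section \ref{sec:E} constructs the energies (Theorem \ref{thm:F}).
\item Section \ref{sec:weak} extends every Lax flow to a weakly continuous flow on
$\cX^s$ (Theorem \ref{thm:weak}).
\item Section \ref{sec:metric}, which is independent of the others, proves
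Theorem \ref{thm:metric}.
\item The Appendix proves the second part of Theorem \ref{thm:gwp}.
\end{itemize}

We close the introduction by deducing the remaining assertions from Theorems
\ref{thm:metric}, \ref{thm:F} and \ref{thm:weak}.

\begin{proof}[Proof of Theorems \ref{thm:hier}, \ref{thm:energy} and of the first
part of Theorem \ref{thm:gwp}]
Let first $-\frac12<s<1$, and let $S_t$ be the group given by Theorem
\ref{thm:weak}, which also gives the uniform bounds. Theorem \ref{thm:F} gives
\eqref{equiv} and the continuity of $\cF^s_\tau$.

\emph{Conservation.} Suppose $\delta_\tau(q)<\delta_0/2$, and take $q_n$ from
Theorem \ref{thm:metric} (iv). Then $N^s_\tau(q_n)\to N^s_\tau(q)$ by Lemma
\ref{lem:N}, so \eqref{cons} holds for $q_n$ with $n$ large by Theorem
\ref{thm:F} (iii). Since $S_tq_n\wto S_tq$, lower semicontinuity yields
\[
N^s_\tau(S_tq)\le2N^s_\tau(q),\qquad
\delta_\tau(S_tq)\le\sqrt2\,\delta_\tau(q),\qquad
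\cF^s_\tau(S_tq)\le\cF^s_\tau(q).
\]
If $\delta_\tau(q)<\delta_0/4$, we may apply this again with $S_tq$ and $-t$ in
place of $q$ and $t$. This proves \eqref{cons}.

\emph{Continuity.} Let $d^s(q_n,q)\to0$ and $t_n\to t$. Choose representatives
with $q_n\wto q$, and $\tau$ so large that $\delta_\tau<\delta_0/4$ at $q$ and at
every $q_n$. Then $S_{t_n}q_n\wto S_tq$ and
\[
\cF^s_\tau(S_{t_n}q_n)=\cF^s_\tau(q_n)\to\cF^s_\tau(q)=\cF^s_\tau(S_tq).
\]
Theorem \ref{thm:F} (ii) gives $d^s(S_{t_n}q_n,S_tq)\to0$.

\emph{The case $s=1$.} We restrict the flow on $\cX^{1/2}$ to $\cX^1$. The energy
$\cE_{GL}$ is continuous on $X^1$ and has the same bounded sets as $d^1(\cdot,1)$
\cite[Theorem 6.1 and Lemma 6.1]{KL1}. It is lower semicontinuous under weak
convergence in $\cX^{1/2}$, and conserved on $\cQ$ by Remark \ref{rmk:GL}. As
above, it follows that $S_t$ preserves $\cX^1$ and $\cE_{GL}$. Now let
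$d^1(q_n,q)\to0$, $q_n\wto q$ and $t_n\to t$. The pairs
$(\partial_xS_{t_n}q_n,|S_{t_n}q_n|^2-1)$ converge weakly in $L^2\times L^2$, and
their norms converge to the norm of the limit. So they converge strongly, and the
first term of \eqref{crit}, for $S_{t_n}q_n$ and $s=1$, tends to zero. The second
does too, by convergence in $X^{1/2}$. Hence $d^1(S_{t_n}q_n,S_tq)\to0$.

For $s>1$, Theorem \ref{thm:gwp} is contained in
\cite[Theorems 1.2 and 1.4]{KL1}.
\end{proof}

\section{The transmission coefficient}\label{sec:T}

In this section $q\in\cQ$, so that $q-q_\infty$ and its derivatives are integrable.

\subsection{The spectral parameter}
Let $\Omega=\{\omega\in\C:\Re\omega>0,\ |\omega|>1\}$ and
\[
\lambda=\frac i2\Bigl(\omega-\frac1\omega\Bigr),\qquad
z=\frac i2\Bigl(\omega+\frac1\omega\Bigr),\qquad
\Lambda=\frac{|\omega|}{\Im\lambda}.
\]
Then $\omega\mapsto\lambda$ maps $\Omega$ conformally onto the upper half-plane
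$\C_+$, and $z^2=\lambda^2-1$, $\Im z>0$. (The variable $\zeta$ of \cite{KL1} is
$i\omega$.) We pass freely between $\omega$ and $\lambda$. Real values
$\omega=\kappa>1$ correspond to the positive imaginary $\lambda$-axis. Using
$2\Im\lambda=(1-|\omega|^{-2})\Re\omega$ and $|\omega\pm i|\ge\Re\omega$ we find
\begin{equation}\label{Lambda}
\Lambda\ge2,\quad 1-\frac1{|\omega|}\ge\frac1\Lambda,\quad
|\omega^2+1|\ge\frac{|\omega|^2}{\Lambda^2},\quad
|\lambda|,|z|\le|\omega|\le2|\lambda|+1 .
\end{equation}
In particular $\Lambda$ stays bounded as $\lambda\to\infty$ along any ray from the
origin in $\C_+$.

\subsection{Jost solutions}
We recall some classical facts, see \cite{FT} and \cite[Section 3]{KL1}. The
system $u_x=Uu$ has unique solutions $u^\pm$, holomorphic in $\lambda\in\C_+$, with
\[
\lim_{x\to-\infty}e^{izx}u^-=\begin{pmatrix}1\\ \bar q_\infty/\omega\end{pmatrix},
\qquad
\lim_{x\to+\infty}e^{-izx}u^+=\begin{pmatrix}-q_\infty/\omega\\1\end{pmatrix}.
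\]
They span the spaces of solutions which decay at $-\infty$ and at $+\infty$
respectively. As $x\to+\infty$, $e^{izx}u^-$ tends to $T^{-1}(\omega)$ times its
limit at $-\infty$, where $T^{-1}(\omega)\ne0$ is the transmission coefficient.

Since $(|u_1|^2-|u_2|^2)'=2\Im\lambda\,|u|^2$, the ratio $m_\omega=u^-_2/u^-_1$
satisfies $|m_\omega|<1$. It solves the Riccati equation
\begin{equation}\label{Ric}
m'=\bar q+2i\lambda m-qm^2 .
\end{equation}
The ratio on the other side is obtained by reflection:
\begin{equation}\label{refl}
m^+_\omega(x;q):=\frac{u_1^+}{u_2^+}(x)=-m_\omega(-x;\check q),\qquad
\check q(x)=\ov{q(-x)} .
\end{equation}
The logarithmic derivative of $e^{izx}u_1^-$ is $r_\omega:=qm_\omega-1/\omega$.
Hence
\begin{equation}\label{A}
u_1^-(0)=e^{A(\omega)}\ \text{ with }\ A(\omega)=A(\omega;q):=\int_{-\infty}^0r_\omega\,dx,
\qquad T^{-1}(\omega)=\exp\int_\R r_\omega\,dx .
\end{equation}

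Let $q$ evolve by a Lax flow. By \eqref{ZC}, $(\partial_t-B)u^\pm$ solves
$u_x=Uu$. It decays at $\pm\infty$, and its asymptotics show that it equals
$\mp izP(\lambda)u^\pm$. Thus
\begin{equation}\label{time}
e^{\pm izP(\lambda)t}u^\pm\quad\text{solves}\quad u_t=Bu .
\end{equation}
As $B$ is traceless, $\det(u^-,u^+)=(1+\omega^{-2})T^{-1}$ is conserved.

\subsection{Two consequences of the Riccati equation}
We put $w_\omega=\ov{\omega m_\omega}$. This is a nonlinear regularisation of $q$,
equal to $q$ when $q$ is constant. For $\omega_1,\omega_2\in\Omega$ let
\[
k(\omega_1,\omega_2)=\frac{\omega_1\bar\omega_2-1}{\omega_1+\bar\omega_2},\qquad
G(\omega_1,\omega_2)=\frac{(\bar w_{\omega_1}w_{\omega_2}-1)^2}
{\omega_1\bar\omega_2\,(1-m_{\omega_1}\bar m_{\omega_2})}.
\]
For a function $\Phi$ of $(\omega_1,\omega_2)$, $\omega\in\Omega$ and $\kappa>1$ we
write
\[
[\Phi]_{\omega,\kappa}=\Phi(\omega,2\kappa)-\Phi(\omega,\kappa)
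-\Phi(\kappa,2\kappa)+\Phi(\kappa,\kappa).
\]
This vanishes if $\Phi$ depends on only one of the two variables.

\begin{lem}\label{lem:id}
For $\omega\in\Omega$ and $\kappa>1$,
\begin{equation}\label{id}
\Bigl[k\cdot\bigl(r_{\omega_1}+\bar r_{\omega_2}
+\partial_x\ln(1-m_{\omega_1}\bar m_{\omega_2})\bigr)\Bigr]_{\omega,\kappa}
=\ov{(w_\omega-w_\kappa)}\,(w_{2\kappa}-w_\kappa)+[G]_{\omega,\kappa}.
\end{equation}
\end{lem}

\begin{proof}
Write $m_j=m_{\omega_j}$. By \eqref{Ric},
\begin{equation}\label{Lagr}
\partial_x\ln(1-m_1\bar m_2)=-qm_1-\bar q\bar m_2
-2i(\lambda_1-\bar\lambda_2)\frac{m_1\bar m_2}{1-m_1\bar m_2}.
\end{equation}
Let $\gamma=1/(\omega_1\bar\omega_2)$ and $Y=\bar w_{\omega_1}w_{\omega_2}$, so that
$m_1\bar m_2=\gamma Y$. We have
$-2i(\lambda_1-\bar\lambda_2)=(\omega_1+\bar\omega_2)(1-\gamma)$ and
$1/\omega_1+1/\bar\omega_2=(\omega_1+\bar\omega_2)\gamma$. Therefore
\[
r_{\omega_1}+\bar r_{\omega_2}+\partial_x\ln(1-m_1\bar m_2)
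=(\omega_1+\bar\omega_2)\,\gamma\,\frac{Y-1}{1-\gamma Y}.
\]
After multiplication by $k$ the right side becomes
$(1-\gamma)(Y-1)/(1-\gamma Y)=Y-1+G$. Now apply $[\,\cdot\,]_{\omega,\kappa}$.
\end{proof}

The second lemma expresses the familiar fact that \eqref{Ric} contracts the
hyperbolic metric of the unit disc.

\begin{lem}\label{lem:stab}
Let $\hat m$ be locally absolutely continuous, $|\hat m|\le1-\varepsilon$ with
$\varepsilon>0$, and $f:=\hat m'-\bar q-2i\lambda\hat m+q\hat m^2\in L^2(\R)$. Then
\[
\|m_\omega-\hat m\|_{L^2}\le\frac4{\varepsilon^2\Im\lambda}\|f\|_{L^2}.
\]
\end{lem}

\begin{proof}
Let $Y=m_\omega\ov{\hat m}$ and $h=(m_\omega-\hat m)/(1-Y)$, so that $|h|<1$. The
computation which gave \eqref{Lagr} shows that
\[
h'=\Bigl(2i\Re\lambda-2i\Im(q\hat m)-2\Im\lambda\,\frac{1+Y}{1-Y}\Bigr)h
+\frac{hm_\omega\bar f-f}{1-Y}.
\]
Since $\Re\frac{1+Y}{1-Y}\ge\varepsilon/2$, we obtain
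$|h|'\le-\varepsilon\Im\lambda\,|h|+2|f|/\varepsilon$. We integrate from $-\infty$
and use Young's inequality and $|m_\omega-\hat m|\le2|h|$.
\end{proof}

\section{The energies}\label{sec:E}

Throughout this section and the next we fix
\[
-\tfrac12<s<1,\qquad\tfrac12<\alpha<\min\{1,1+s\},\qquad
\nu=\tfrac\alpha2-\tfrac14>0 .
\]
Let $\cO_\tau=\{q\in\cX^s:\delta_\tau(q)<\delta_0\}$, with $\delta_0$ to be chosen.

\begin{thm}\label{thm:F}
If $\delta_0=\delta_0(s)$ is small enough, there are functionals $\cF^s_\tau$ on
$\cO_\tau$, invariant under constant phases, with the following properties.
\begin{enumerate}[(i)]
\item The estimate \eqref{equiv} holds, with $C\delta_0\le\frac12$.
\item Let $q_n,q\in\cO_\tau$ and $q_n\wto q$. Then
$\cF^s_\tau(q)\le\liminf\cF^s_\tau(q_n)$. Moreover
$\cF^s_\tau(q_n)\to\cF^s_\tau(q)$ if and only if $d^s(q_n,q)\to0$.
\item If $q\in\cQ$ and $\delta_\tau(q)<\delta_0/2$, then \eqref{cons} holds for
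every Lax flow.
\end{enumerate}
\end{thm}

In this section sums over $\kappa$ run over $\{\tau,2\tau,4\tau,\dots\}$, and
implicit constants depend only on $s$ and $\alpha$ unless indicated.

\subsection{The energy norm}
We have $N^s_\tau(q)=\|V(q)\|$, where
\[
V(q)=\Bigl(\kappa^s(R_{2\kappa}q-R_\kappa q),\
\kappa^s\frac{|R_\kappa q|^2-1}{2\kappa}\Bigr)_\kappa\in\ell^2(L^2\times L^2).
\]

\begin{lem}\label{lem:N}
Let $d=d^s(q,1)$. Then $N^s_\tau(q)\lesssim d+d^2$ uniformly in $\tau\ge2$, and
$d\lesssim_\tau N^s_\tau(q)$. If $q_n\wto q$, then
$N^s_\tau(q)\le\liminf N^s_\tau(q_n)$, and $d^s(q_n,q)\to0$ if and only if
$\|V(q_n)-V(q)\|\to0$.
\end{lem}

\begin{proof}
Since $R_{2\kappa}-R_\kappa=\kappa(2\kappa+\partial_x)^{-1}(\kappa+\partial_x)^{-1}\partial_x$
and $|s|<1$, Plancherel's theorem gives
\begin{equation}\label{LP}
\sum_\kappa\kappa^{2s}\|R_{2\kappa}u-R_\kappa u\|_{L^2}^2
\sim\int_\R(\tau^2+\xi^2)^{s-1}|\widehat{u'}(\xi)|^2\,d\xi .
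\end{equation}
With $q=e^{i\varphi}+b$ as in Theorem \ref{thm:metric} (i), we have
$\|q'\|_{H^{s-1}}\lesssim d$ and $R_\kappa q=e^{i\varphi}+b_\kappa$, where
$b_\kappa=R_\kappa b-i\kappa^{-1}R_\kappa(\varphi'e^{i\varphi})$. Here
\[
\|b_\kappa\|_{L^2}\lesssim\kappa^{\max\{-s,0\}}d,\qquad
\|b_\kappa\|_{L^4}\lesssim\|b_\kappa\|_{H^{1/4}}\lesssim\kappa^{\max\{\frac14-s,0\}}d,
\]
and so
\begin{equation}\label{tail}
\kappa^{2s-2}\bigl\||R_\kappa q|^2-1\bigr\|_{L^2}^2
\lesssim\kappa^{-\min\{1+2s,\,2-2s\}}(d^2+d^4).
\end{equation}
The two inequalities and the last assertion follow from \eqref{LP}, the summable
bound \eqref{tail} and Theorem \ref{thm:metric} (iii). Finally, $q_n\wto q$ implies
$R_\kappa q_n\to R_\kappa q$ pointwise (see \eqref{point}), so Fatou's lemma gives
the lower semicontinuity.
\end{proof}

\subsection{The Riccati equation for rough potentials}
We abbreviate
\[
\|u\|_+=\|u\|_{H^\alpha},\qquad\|u\|_-=\|u\|_{H^{\alpha-1}},\qquad
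|u|_*=\|u\|_{L^\infty}+\|u'\|_-\,.
\]
The operator $(1+\partial_x)^{-1}$ is an isometry from $H^{\alpha-1}$ onto
$H^\alpha$, and
\begin{equation}\label{prod}
|u|_*\lesssim\|u\|_+,\qquad\|uv\|_-\lesssim|u|_*\|v\|_-\,.
\end{equation}
Indeed, the low frequencies of $u$ lie in $W^{1,\infty}$ and the high ones in
$H^\alpha$, and both spaces act by multiplication on $H^{\alpha-1}$ because
$|\alpha-1|<\frac12<\alpha$. Since $L^2$ is dense in $H^{\alpha-1}$, we also have
for each $v\in H^{\alpha-1}$
\begin{equation}\label{strong}
\sup_n|u_n|_*<\infty\ \text{ and }\ u_n\to0\text{ pointwise}
\quad\Longrightarrow\quad\|u_nv\|_-\to0 .
\end{equation}

Given $q\in\cX^s$ and $\kappa$, put
\[
\rho(x)=\kappa^{-1}\ov{R_\kappa q(x/\kappa)},\qquad
\Gamma=|\rho|^2-\kappa^{-2},\qquad
\eta_\kappa^2=\|\rho'\|_-^2+\|\Gamma\|_{L^2}^2 .
\]
Then $\rho+\rho'=\kappa^{-1}\bar q(\cdot/\kappa)$ and
\begin{equation}\label{eta0}
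\kappa^3\eta_\kappa^2=\int_\R(1+\xi^2/\kappa^2)^{\alpha-2}|\widehat{q'}(\xi)|^2\,d\xi
+\bigl\||R_\kappa q|^2-1\bigr\|_{L^2}^2 .
\end{equation}
As $\alpha-1<s<1$, we have
$\sum_\kappa\kappa^{2s-2}(1+\xi^2/\kappa^2)^{\alpha-2}\sim(\tau^2+\xi^2)^{s-1}$.
Comparing with \eqref{LP}, and marking by an index $n$ the objects which belong to
a second potential $q_n$, we obtain
\begin{equation}\label{eta}
\begin{split}
\sum_\kappa\kappa^{1+2s}\eta_\kappa^2&\sim N^s_\tau(q)^2,\\
\sum_\kappa\kappa^{1+2s}\bigl(\|\rho_n'-\rho'\|_-^2+\|\Gamma_n-\Gamma\|_{L^2}^2\bigr)
&\sim\|V(q_n)-V(q)\|^2 .
\end{split}
\end{equation}

\begin{lem}\label{lem:m}
Let $\delta_0$ be small, $q\in\cO_\tau$, $\delta=\delta_\tau(q)$ and
$\kappa\in\{\tau,2\tau,\dots\}$. Then \eqref{Ric} with $\omega=\kappa$ has a unique
solution of the form $m_\kappa(x)=(\rho+g)(\kappa x)$ with $\|g\|_+\le\delta_0$.
With $w_\kappa=\kappa\bar m_\kappa$ it satisfies
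\begin{equation}\label{mest}
\|m_\kappa\|_{L^\infty}\lesssim\delta,\qquad\|g\|_+\lesssim\delta\eta_\kappa,\qquad
\|w_\kappa-R_\kappa q\|_{L^2}\lesssim\delta\kappa^{1/2}\eta_\kappa .
\end{equation}
For $q\in\cQ$ it is the function $m_\kappa$ of Section \ref{sec:T}. The potential
$q$ is determined by $m_\kappa$. If $q_n\in\cO_\tau$ and $q_n\wto q$, then
$m_\kappa(x;q_n)\to m_\kappa(x;q)$ for every $x$.
\end{lem}

\begin{proof}
By \eqref{eta}, $\eta_\kappa\lesssim\delta^2$. Every unit interval contains a point
where $|\rho|^2\le\kappa^{-2}+\eta_\kappa$. The oscillation of $\rho$ on such an
interval is $O(\|\rho'\|_-)$, because the indicator functions of its subintervals
are bounded in $H^{1-\alpha}$. Hence $|\rho|_*\lesssim\delta$.

Since $2i\lambda=\kappa^{-1}-\kappa$, equation \eqref{Ric} is equivalent to
\begin{equation}\label{fix}
g=F(g):=-(1+\partial_x)^{-1}\bigl((\rho+g)(\Gamma+\bar\rho g)+(\rho+g)^2\bar\rho'\bigr).
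\end{equation}
By \eqref{prod}, $\|F(0)\|_+\lesssim\delta\eta_\kappa$, and $F$ has Lipschitz
constant $O(\delta_0^2)$ on the ball $\|g\|_+\le\delta_0$. The contraction
principle gives existence, uniqueness and \eqref{mest}. We take $\delta_0$ so small
that $|m_\kappa|\le\frac12$. For $q\in\cQ$, Lemma \ref{lem:stab} with $f=0$
identifies this solution with $u_2^-/u_1^-$.

If two potentials have the same $m_\kappa$, their difference $v$ satisfies
$\bar v=vm_\kappa^2$ by \eqref{Ric}. Thus $(1-|m_\kappa|^4)v=0$, and $v=0$.

Let $q_n\wto q$. Then $\rho_n\to\rho$ pointwise, and $\rho_n'\to\rho'$ in
$H^{\alpha-1}_{\rm loc}$ by Rellich's theorem. Every subsequence of $(g_n)$ has a
further subsequence which converges weakly in $H^\alpha$ and pointwise. By
\eqref{prod} and \eqref{strong} its limit solves \eqref{fix}, and so equals $g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:F}}
For $q\in\cO_\tau$ we use the right side of \eqref{id} with $\omega=2\kappa$ to
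define
\begin{equation}\label{F}
e_\kappa=|w_{2\kappa}-w_\kappa|^2+[G]_{2\kappa,\kappa},\qquad
\cF^s_\tau(q)=\sum_\kappa\kappa^{2s}\int_\R e_\kappa\,dx .
\end{equation}
The density $e_\kappa$ is invariant under constant phases, and it is real because
$G(\omega_2,\omega_1)=\ov{G(\omega_1,\omega_2)}$.

\smallbreak
\noindent\textbf{Step 1. Equivalence with the norm.}
Let $\Delta=w_{2\kappa}-w_\kappa$ and $y=(|w_\kappa|^2-1)/\kappa$. For
$\omega_1,\omega_2\in\{\kappa,2\kappa\}$ we have $|w_{\omega_j}|\lesssim\delta\kappa$,
and therefore
\[
G(\omega_1,\omega_2)=\frac{\kappa^2}{\omega_1\omega_2}
\bigl(y+O(\delta|\Delta|)\bigr)^2\bigl(1+O(\delta^2)\bigr).
\]
Since $[\kappa^2/(\omega_1\omega_2)]_{2\kappa,\kappa}=\frac14$, this gives the
pointwise relation
\begin{equation}\label{dens}
e_\kappa=(1+O(\delta))\Bigl(|w_{2\kappa}-w_\kappa|^2
+\frac{(|w_\kappa|^2-1)^2}{4\kappa^2}\Bigr).
\end{equation}
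Define $W(q)$ like $V(q)$, with $w_\kappa$ in place of $R_\kappa q$, and let
$h_\kappa=w_\kappa-R_\kappa q$. Then
\begin{equation}\label{WV}
W(q)-V(q)=\Bigl(\kappa^s(h_{2\kappa}-h_\kappa),\
\kappa^s\Re\Bigl(\bar h_\kappa\,\frac{w_\kappa+R_\kappa q}{2\kappa}\Bigr)\Bigr)_\kappa ,
\end{equation}
and the last fraction is $O(\delta)$. By \eqref{mest} and \eqref{eta},
$\|W(q)-V(q)\|\lesssim\delta N^s_\tau(q)$. By \eqref{dens},
$\cF^s_\tau(q)=(1+O(\delta))\|W(q)\|^2$. This proves (i).

\smallbreak
\noindent\textbf{Step 2. Weak and strong convergence.}
Let $q_n\wto q$ in $\cO_\tau$. By Lemma \ref{lem:m}, $W(q_n)\to W(q)$ and
$e_\kappa(q_n)\to e_\kappa(q)$ at every point $(\kappa,x)$. The densities are
nonnegative, so Fatou's lemma gives lower semicontinuity. By \eqref{dens}, each of
$\kappa^{2s}e_\kappa$ and $|W|^2$ dominates a multiple of the other. Dominated
convergence, in the version with $L^1$-convergent majorants, shows that
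\[
\cF^s_\tau(q_n)\to\cF^s_\tau(q)\quad\Longleftrightarrow\quad\|W(q_n)-W(q)\|\to0 .
\]
In view of Lemma \ref{lem:N}, (ii) follows for small $\delta_0$ once we know that
\begin{equation}\label{diff}
\|(W-V)(q_n)-(W-V)(q)\|\lesssim\delta_0\|V(q_n)-V(q)\|+o(1).
\end{equation}
For fixed $\kappa$, the contraction property and \eqref{prod} give
\[
\|g_n-g\|_+\le2\|F_n(g)-F(g)\|_+
\lesssim\delta_0\bigl(\|\rho_n'-\rho'\|_-+\|\Gamma_n-\Gamma\|_{L^2}\bigr)
+\varepsilon_{n,\kappa},
\]
where
\[
\varepsilon_{n,\kappa}=\bigl\|(\rho_n-\rho)\Gamma
+\bigl((\rho_n+g)\bar\rho_n-(\rho+g)\bar\rho\bigr)g
+(\rho_n+\rho+2g)(\rho_n-\rho)\bar\rho'\bigr\|_-\,.
\]
Here $\varepsilon_{n,\kappa}\lesssim\eta_\kappa(q)$ uniformly in $n$, and
$\varepsilon_{n,\kappa}\to0$ as $n\to\infty$ by \eqref{strong}. Since
$h_\kappa(x)=\kappa\bar g(\kappa x)$, summation with \eqref{eta} yields
\[
\sum_\kappa\kappa^{2s}\|h_\kappa(q_n)-h_\kappa(q)\|_{L^2}^2
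\lesssim\delta_0^2\|V(q_n)-V(q)\|^2+o(1).
\]
The fraction in \eqref{WV} is uniformly bounded and converges pointwise, so
\eqref{diff} follows.

\smallbreak
\noindent\textbf{Step 3. Conservation.}
Let $q\in\cQ\cap\cO_\tau$. We integrate \eqref{id} with $\omega=2\kappa$ over $\R$.
The logarithms have the same limits at both ends, and \eqref{A} gives
\begin{equation}\label{trace}
3\int_\R e_\kappa\,dx=\Bigl(2\kappa+\frac1{2\kappa}\Bigr)\ln|T^{-1}(2\kappa)|
-\Bigl(\kappa+\frac1\kappa\Bigr)\ln|T^{-1}(\kappa)| .
\end{equation}
Hence $\cF^s_\tau(S_tq)=\cF^s_\tau(q)$ as long as $S_tq\in\cO_\tau$. At such times
(i) gives $N^s_\tau(S_tq)^2\le3N^s_\tau(q)^2$, and so
$\delta_\tau(S_tq)\le\sqrt2\,\delta_\tau(q)$. The function
$t\mapsto\delta_\tau(S_tq)$ is continuous by Lemma \ref{lem:N}. If
$\delta_\tau(q)<\delta_0/2$, the solution therefore never leaves $\cO_\tau$. This
proves (iii). \qed

\begin{rmk}\label{rmk:GL}
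For $q\in\cQ$ the quantity \eqref{eta0} is bounded in $\kappa$. Taking
$\tau=\kappa\to\infty$ in \eqref{mest} we get
$\|w_\kappa-R_\kappa q\|_{L^2}=o(1/\kappa)$, and then \eqref{dens} shows that
$2\kappa^2\int e_\kappa\,dx\to\cE_{GL}(q)$. By \eqref{trace}, every Lax flow
conserves $\cE_{GL}$ on $\cQ$.
\end{rmk}

\section{Weak continuity of the flows}\label{sec:weak}

The next theorem is about $\cX^s$ rather than its quotient, so it also determines
the phase of the solution.

\begin{thm}\label{thm:weak}
Let $-\frac12<s<1$. Every Lax flow extends to a group $(S_t)$ on $\cX^s$ which
commutes with constant phases. The orbit of a bounded set is bounded, and
\[
q_n\wto q,\quad t_n\to t\qquad\Longrightarrow\qquad S_{t_n}q_n\wto S_tq .
\]
\end{thm}

We first estimate the Jost solutions on the whole upper half-plane. In Subsections
\ref{subs:m} and \ref{subs:A} we assume that $q\in\cQ$ and $d^s(q,1)\le R$, and we
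write $q=e^{i\varphi}+b$ as in Theorem \ref{thm:metric} (i). Implicit constants may
now depend on $R$. The letter $\ell$ denotes a positive exponent, independent of
$q$ and $\omega$, which may increase from line to line.

\subsection{The Riccati equation up to the real axis}\label{subs:m}
By Lemma \ref{lem:N}, $\delta_\kappa(q)\lesssim\kappa^{-\nu}$. So there is
$\kappa_0=\kappa_0(R)\ge2$ such that Lemma \ref{lem:m} applies with $\tau=\kappa$
for every real $\kappa\ge\kappa_0$, and
\begin{equation}\label{small}
\|m_\kappa\|_{L^\infty}\le\tfrac12,\qquad
\|m_\kappa\|_{L^\infty}\lesssim\kappa^{-\nu}\qquad(\kappa\ge\kappa_0).
\end{equation}
For $\vartheta\in\mathbb S^1$ and fixed $x$, the function
$h=1-\Re(\vartheta m_\omega(x))$ is positive and harmonic in $\lambda\in\C_+$.
Harnack's inequality gives $h(\lambda)\ge h(iy)\,y\Im\lambda/|\lambda+iy|^2$ for
$y>0$. We let $iy$ correspond to $\kappa=\max\{\kappa_0,|\omega|\}$, and obtain
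\begin{equation}\label{Harnack}
1-|m_\omega(x)|\gtrsim\Lambda^{-1}\qquad(\omega\in\Omega).
\end{equation}
By \eqref{refl}, the bounds \eqref{small} and \eqref{Harnack} hold for $m^+$ too.

\begin{lem}\label{lem:L2}
For all $\omega\in\Omega$ we have
$\|w_\omega-e^{i\varphi}\|_{L^2}\lesssim|\omega|^{1-\alpha}\Lambda^\ell$.
\end{lem}

\begin{proof}
We build an approximate solution $\hat m=\omega^{-1}e^{-i\varphi}+g$ of
\eqref{Ric}. The correction $g$ is to absorb the rough terms by solving
\[
g'+Kg=\bar b-b\,\hat m^2,\qquad K=C_0|\omega|\Lambda^{1/(2\nu)},
\]
where $C_0=C_0(R)$ is large. In terms of $\tilde g=g(\cdot/K)$,
$\tilde b=K^{-1}b(\cdot/K)$ and $\tilde e=\omega^{-1}e^{-i\varphi(\cdot/K)}$ this
reads
\[
\tilde g=(1+\partial_x)^{-1}\bigl(\ov{\tilde b}-\tilde b(\tilde e+\tilde g)^2\bigr),
\qquad\text{with}\quad\|\tilde b\|_-\lesssim K^{\frac12-\alpha}=K^{-2\nu},\quad
|\tilde e|_*\lesssim1 .
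\]
By \eqref{prod}, the right side is a contraction of the unit ball of $H^\alpha$ if
$C_0$ is large, and the fixed point satisfies $\|\tilde g\|_+\lesssim K^{-2\nu}$.
Enlarging $C_0$ if necessary, we have
\[
\|g\|_{L^\infty}\le\frac1{2\Lambda},\qquad\|g\|_{L^2}\lesssim K^{-\alpha}.
\]
Thus $|\hat m|\le1-1/(2\Lambda)$ by \eqref{Lambda}. Since $b$ is continuous, $g$ is
$C^1$. Using $1+2i\lambda/\omega-1/\omega^2=0$, we compute
\[
f=\hat m'-\bar q-2i\lambda\hat m+q\hat m^2
=-i\omega^{-1}\varphi'e^{-i\varphi}
+\bigl(2\omega^{-1}-2i\lambda-K+e^{i\varphi}g\bigr)g .
\]
Hence $\|f\|_{L^2}\lesssim K^{1-\alpha}$, and Lemma \ref{lem:stab} gives
\[
\|m_\omega-\omega^{-1}e^{-i\varphi}\|_{L^2}
\lesssim\Lambda^3|\omega|^{-1}K^{1-\alpha}+K^{-\alpha}
\lesssim|\omega|^{-\alpha}\Lambda^\ell .\qedhere
\]
\end{proof}

\subsection{The size of the Jost solution}\label{subs:A}
The function $A$ in \eqref{A} cannot be bounded in terms of $R$, because the mass
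and the change of phase on a half-line are not controlled in $X^s$. The next
proposition shows that these two real numbers are the only obstruction.

\begin{prop}\label{prop:A}
There are $\mu,\theta\in\R$, depending on $q$, such that
\[
\Bigl|A(\omega)-\frac{\mu\omega+i\theta}{\omega^2+1}\Bigr|
\lesssim|\omega|^{-\nu}\Lambda^\ell\qquad\text{for all }\omega\in\Omega .
\]
\end{prop}

\begin{proof}
For a function $Z$ on $\Omega$ let
$\cL_{\omega,\kappa}Z=[\,k\cdot(Z(\omega_1)+\ov{Z(\omega_2)})\,]_{\omega,\kappa}$.
We call $(\omega,\kappa)$ admissible if $\kappa\in\{\kappa_0,2\kappa_0,4\kappa_0,\dots\}$
and $\kappa/\kappa_0\le|\omega|\le4\kappa$. Every $\omega\in\Omega$ belongs to an
admissible pair, and then $|\omega|\sim\kappa$.

\smallbreak
\noindent\textbf{Step 1. An approximate linear relation.}
We claim that for admissible pairs
\begin{equation}\label{LA}
|\cL_{\omega,\kappa}A|\lesssim\kappa^{1-\nu}\Lambda^\ell .
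\end{equation}
To see this, integrate \eqref{id} over $(-\infty,0]$. In every term
$\omega_1\in\{\omega,\kappa\}$ and $\omega_2\in\{\kappa,2\kappa\}$, so
$|k|\lesssim\kappa$. By \eqref{small} the logarithms contribute $O(\kappa^{1-\nu})$.
Also by \eqref{small}, $|w_{\omega_2}|\le\kappa$ and the denominator of $G$ is of
size $\kappa^2$. Hence
\[
|G(\omega_1,\omega_2)|\lesssim|w_{\omega_1}-e^{i\varphi}|^2+|w_{\omega_2}-e^{i\varphi}|^2 .
\]
By Lemma \ref{lem:L2}, the $L^1$ norm of the right side of \eqref{id} is
$O(\kappa^{2-2\alpha}\Lambda^\ell)$. Since $2-2\alpha=1-4\nu$, \eqref{LA} follows.

\smallbreak
\noindent\textbf{Step 2. One scale.}
Let $\cH$ be the real vector space of the functions
\[
H(\omega)=i\beta+\frac{\mu\omega+i\theta}{\omega^2+1},\qquad\beta,\mu,\theta\in\R .
\]
A direct computation gives
\[
k(\omega_1,\omega_2)\bigl(H(\omega_1)+\ov{H(\omega_2)}\bigr)
=h(\omega_1)+\ov{h(\omega_2)},\qquad
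h(\omega)=\frac\mu2+\frac{i\theta\omega-\mu}{\omega^2+1}.
\]
So $\cL_{\omega,\kappa}$ vanishes on $\cH$. The numbers $H(\kappa)\in\C$ and
$\Im H(2\kappa)\in\R$ can be prescribed freely and determine $H$, and
\begin{equation}\label{coef}
|\beta|+\kappa^{-1}|\mu|+\kappa^{-2}|\theta|\lesssim|H(\kappa)|+|H(2\kappa)| .
\end{equation}
Choose $H_\kappa\in\cH$, with coefficients $\beta_\kappa,\mu_\kappa,\theta_\kappa$,
so that $Z=A-H_\kappa$ satisfies $Z(\kappa)=0$ and $Z(2\kappa)\in\R$. Then
\[
\cL_{\omega,\kappa}A=\cL_{\omega,\kappa}Z
=\frac{\kappa(\omega^2+1)}{(\omega+\kappa)(\omega+2\kappa)}Z(\omega)
+\bigl(k(\omega,2\kappa)-k(\kappa,2\kappa)\bigr)Z(2\kappa).
\]
For $\omega=2\kappa$ the right side equals $\frac{4\kappa^2+1}{6\kappa}Z(2\kappa)$,
so \eqref{LA} gives $|Z(2\kappa)|\lesssim\kappa^{-\nu}$. For general $\omega$, the
coefficient of $Z(\omega)$ has modulus $\gtrsim\kappa\Lambda^{-2}$ by
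\eqref{Lambda}. Therefore
\begin{equation}\label{scale}
|A(\omega)-H_\kappa(\omega)|\lesssim\kappa^{-\nu}\Lambda^\ell
\qquad\text{for admissible }(\omega,\kappa).
\end{equation}

\smallbreak
\noindent\textbf{Step 3. Matching the scales.}
The points $2\kappa$ and $4\kappa$ are admissible both with $\kappa$ and with
$2\kappa$, and $\Lambda\le3$ there. By \eqref{scale} and \eqref{coef},
\[
|\beta_{2\kappa}-\beta_\kappa|+\kappa^{-1}|\mu_{2\kappa}-\mu_\kappa|
+\kappa^{-2}|\theta_{2\kappa}-\theta_\kappa|\lesssim\kappa^{-\nu}.
\]
Put $\mu=\mu_{\kappa_0}$, $\theta=\theta_{\kappa_0}$ and
$\beta=\lim_{\kappa\to\infty}\beta_\kappa$. Summing geometric series we get
\[
|\beta_\kappa-\beta|+\kappa^{-1}|\mu_\kappa-\mu|+\kappa^{-2}|\theta_\kappa-\theta|
\lesssim\kappa^{-\nu}.
\]
Together with \eqref{scale} and \eqref{Lambda}, this proves the proposition with
$A-i\beta$ in place of $A$.

It remains to show that $\beta=0$, that is, $A(\kappa)\to0$ as $\kappa\to\infty$ for
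fixed $q\in\cQ$. The bounded function $v=\kappa m_\kappa-\bar q$ solves
\[
v'+\kappa v=-\bar q'+m_\kappa(1-|q|^2-qv).
\]
Since $|m_\kappa|<1$, it follows that
$(\kappa-\|q\|_{L^\infty})\|v\|_{L^1}\le\|q'\|_{L^1}+\||q|^2-1\|_{L^1}$ for large
$\kappa$. Hence $r_\kappa=\kappa^{-1}(|q|^2-1+qv)$ tends to zero in $L^1$.
\end{proof}

\subsection{The transfer matrix in time}
Fix a Lax flow. By Lemma \ref{lem:N} and Theorem \ref{thm:F} (iii), for each $R_0$
there is $R$ such that
\begin{equation}\label{apriori}
q\in\cQ,\quad d^s(q,1)\le R_0\qquad\Longrightarrow\qquad
d^s(S_tq,1)\le R\quad\text{for all }t\in\R .
\end{equation}
For such $q$, let $\Psi(t,\lambda)$ solve $\Psi_t=B\Psi$, $\Psi(0,\lambda)=I$, where
$B$ is evaluated on $S_tq$ at $x=0$. Then $\Psi$ is entire in $\lambda$,
$\det\Psi=1$, and $\Psi(t,\bar\lambda)=J\ov{\Psi(t,\lambda)}J$. For
$\lambda\in\C_+$ put
\[
M(t)=\begin{pmatrix}1&m^+_\omega(0;S_tq)\\ m_\omega(0;S_tq)&1\end{pmatrix},\qquad
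a=A(\omega;S_tq)-A(\omega;q).
\]
By \eqref{time}, $\Psi(t)$ maps each column of $M(0)$ to a multiple of the same
column of $M(t)$. The first factor is given by \eqref{A}, and the second by
$\det\Psi=1$. Thus
\begin{equation}\label{Psi}
\Psi(t)=M(t)\diag\Bigl(e^{a-izPt},\ e^{-a+izPt}\,\frac{\det M(0)}{\det M(t)}\Bigr)M(0)^{-1}.
\end{equation}

\begin{prop}\label{prop:Psi}
Let $q$ be as in \eqref{apriori} and $|t|\le t_0$. Then
\[
\ln\|\Psi(t,\lambda)\|\lesssim(1+|\lambda|)^\ell\quad(\lambda\in\C),\qquad
|a(\omega)|\lesssim|\omega|^{-\nu}\Lambda^\ell\quad(\omega\in\Omega),
\]
with constants depending only on $s$, $R_0$, $t_0$ and $P$.
\end{prop}

\begin{proof}
We use the Hilbert-Schmidt norm, so that $v=\ln\|\Psi(t,\cdot)\|$ is smooth,
positive and subharmonic on $\C$, with $v(\bar\lambda)=v(\lambda)$. By
\eqref{Harnack}, $|\det M|\gtrsim\Lambda^{-1}$ at both times. So \eqref{Psi} gives
\begin{equation}\label{va}
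\bigl|v-|\Re(a-izPt)|\bigr|\lesssim\ln\Lambda\qquad\text{on }\C_+ .
\end{equation}
By Proposition \ref{prop:A}, applied to $q$ and to $S_tq$, there are
$\mu,\theta\in\R$ with
\begin{equation}\label{poles}
a(\omega)=\frac{\mu+\theta}{2(\omega-i)}+\frac{\mu-\theta}{2(\omega+i)}
+O(|\omega|^{-\nu}\Lambda^\ell).
\end{equation}
Let $L=1+|\mu|+|\theta|$. We shall see that $L$ is bounded, because an entire
function cannot follow the poles in \eqref{poles}.

By \eqref{va}, \eqref{poles} and \eqref{Lambda},
$v(\lambda)\lesssim L(1+|\lambda|)^{2\ell}|\Im\lambda|^{-\ell}$ off the real axis.
The singular factor can be removed, as in the theorems of Levinson and Domar
\cite{Domar}. Indeed, a nonnegative subharmonic function satisfies, for every $p>0$,
\[
v(\lambda_0)^p\le C_p\iint_{|\lambda-\lambda_0|<1}v^p ,
\]
see \cite[Theorem 9.20]{GT}. We take $p=1/(2\ell)$. Since $|\Im\lambda|^{-1/2}$ is
integrable on unit discs, uniformly in the centre, we get
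\begin{equation}\label{order}
v(\lambda)\lesssim L(1+|\lambda|)^{2\ell}\qquad\text{on }\C .
\end{equation}

Now take $\omega=\varepsilon\pm i$ with $0<\varepsilon\le1$, and choose the sign so
that $|\mu\pm\theta|=L-1$. Then $|\lambda|\le2$, so $v\le C_1L$ by \eqref{order},
with $C_1$ independent of $\varepsilon$. On the other hand, \eqref{va} and
\eqref{poles} give $v\ge(L-1)/(2\varepsilon)-L-C_\varepsilon$. With
$\varepsilon=1/(4C_1+4)$ we conclude that $L\lesssim1$. Both assertions now follow
from \eqref{order}, \eqref{poles} and \eqref{Lambda}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}\

\noindent\textbf{Step 1. There is only one limit point.}
Let $q_n\in\cQ$, $q_n\wto q\in\cX^s$ and $t_n\to t$. We claim that $S_{t_n}q_n$
converges weakly. The sequence is bounded by \eqref{apriori}, so it suffices to show
that any two subsequential weak limits $Q^1,Q^2$ coincide.

Let $\Psi_n$, $M_n$, $a_n$ be the objects in \eqref{Psi} for $q_n$ and $t_n$. By
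Proposition \ref{prop:Psi} and Montel's theorem we may thin out the two subsequences
so that, along the $j$-th one,
\[
\Psi_n(t_n)\to\Psi^j\ \text{ on }\C,\qquad
a_n\to a^j,\quad M_n(t_n)\to M^j,\quad M_n(0)\to M^j_0\ \text{ on }\C_+,
\]
locally uniformly. By Lemma \ref{lem:m} and \eqref{refl}, the value of $M_0^j$ at a
real point $\omega=\kappa\ge\kappa_0$ depends only on $q$. Hence $M_0^1=M_0^2$ by
the identity theorem. By the same lemma, the lower left entry of $M^j(\kappa)$ is
$m_\kappa(0;Q^j)$.

The function $\Theta=\Psi^1(\Psi^2)^{-1}$ is entire, and it has finite order by
Proposition \ref{prop:Psi} and $\det\Psi^2=1$. When we pass to the limit in
\eqref{Psi} and form $\Theta$, both the initial data and the factors $e^{\pm izPt}$
cancel:
\begin{equation}\label{Theta}
\Theta=M^1\diag\Bigl(e^{a^1-a^2},\ e^{a^2-a^1}\,\frac{\det M^2}{\det M^1}\Bigr)(M^2)^{-1}
\qquad\text{on }\C_+ .
\end{equation}
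By \eqref{Harnack} and Proposition \ref{prop:Psi}, $\Theta$ is bounded on each ray
from the origin in $\C_+$. By symmetry it is bounded on each such ray in the lower
half-plane. Finitely many nonreal rays divide $\C$ into sectors of arbitrarily small
opening. The Phragm\'en-Lindel\"of principle therefore shows that $\Theta$ is
bounded, and hence constant.

As $\omega=\kappa\to\infty$ we have $M^j\to I$ by \eqref{small}, and $a^j\to0$.
So $\Theta=I$. The first column of the identity $M^2=M^1\diag(\cdots)$ now gives
$e^{a^1-a^2}=1$ and $m_\kappa(0;Q^1)=m_\kappa(0;Q^2)$ for $\kappa\ge\kappa_0$. The
same argument applies to the translates of $q_n$, with the same $\kappa_0$. Hence
$m_\kappa(x;Q^1)=m_\kappa(x;Q^2)$ for all $x$, and $Q^1=Q^2$ by Lemma \ref{lem:m}.

\smallbreak
\noindent\textbf{Step 2. The extension.}
By interlacing two sequences we see that the limit in Step 1 depends only on
$(t,q)$. We call it $S_tq$. By Theorem \ref{thm:metric} (iv) this defines $S_t$ on
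all of $\cX^s$. It extends the given flow and commutes with constant phases. Orbits
of bounded sets are bounded, by \eqref{apriori} and lower semicontinuity.

On bounded sets, weak convergence is the same as convergence in the metrizable space
$H^{-1}_{\rm loc}$. Given $q_n\wto q$ in $\cX^s$ and $t_n\to t$, we can therefore
choose $p_n\in\cQ$ with $d^s(p_n,q_n)\le1$ such that $p_n-q_n\to0$ and
$S_{t_n}p_n-S_{t_n}q_n\to0$ in $H^{-1}_{\rm loc}$. Then $p_n\wto q$, and Step 1 gives
$S_{t_n}q_n\wto S_tq$. The group law passes to the limit by this continuity. \qed

\section{The metric space}\label{sec:metric}

Here we prove Theorem \ref{thm:metric}. Let $-\frac12<s\le1$ and
\[
\|u\|_y=\|\sech(\cdot-y)u\|_{H^s},\qquad D_q(y)=\min_{|\vartheta|=1}\|q-\vartheta\|_y,
\]
so that $d^s(q,1)=\|D_q\|_{L^2}$. We begin with some linear estimates. The standard
localisation properties
\begin{equation}\label{loc}
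\int_\R\|\sech(\cdot-y)u\|_{H^r}^2\,dy\sim_r\|u\|_{H^r}^2,\qquad
\|u\|_y\lesssim e^{|y-y'|}\|u\|_{y'}
\end{equation}
hold for all real Sobolev exponents. In particular
$d^s(q,1)^2\sim\sum_{j\in\Z}D_q(j)^2$ and $\sup D_q\lesssim d^s(q,1)$. Next, the
function $\mathbf 1_{x<0}\,e^{\kappa x}\cosh x$ belongs to $H^{-s}$, because
$-s<\frac12$ and $\kappa\ge2$. Hence
\begin{equation}\label{point}
|R_\kappa u(y)|+\|\sech(\cdot-y)u'\|_{H^{s-1}}\lesssim_\kappa\|u\|_y .
\end{equation}
If $q_n\wto q$, then $\sech(\cdot-y)q_n$ converges weakly in $H^s$, and so
$R_\kappa q_n(y)\to R_\kappa q(y)$. Finally,
\begin{equation}\label{Poinc}
\int_\R\|u-u(y)\|_y^2\,dy\lesssim\|u'\|_{L^2}^2,\qquad
\int_\R\|u-R_\kappa u(y)\|_y^2\,dy\lesssim_\kappa\|u'\|_{H^{s-1}}^2 .
\end{equation}
The first estimate follows from $s\le1$ and
$\|u(\cdot+h)-u\|_{L^2}\le|h|\,\|u'\|_{L^2}$. For the second, split $u=u_1+u_2$ in
frequency, with $\|u_1'\|_{L^2}+\|u_2\|_{H^s}\lesssim\|u'\|_{H^{s-1}}$. For $u_1$ use
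the first estimate and $\|u_1-R_\kappa u_1\|_{L^2}\le\|u_1'\|_{L^2}$. For $u_2$ use
\eqref{loc} and $\|R_\kappa u_2\|_{L^2}\lesssim_\kappa\|u_2\|_{H^s}$.

\begin{proof}[Proof of Theorem \ref{thm:metric}]\

\noindent\textbf{Step 1. Decomposition.}
Let $\vartheta_j$ attain the minimum in $D_q(j)$. Then
$|\vartheta_{j+1}-\vartheta_j|\lesssim D_q(j)+D_q(j+1)$. Choose $\varphi$ piecewise
linear with $e^{i\varphi(j)}=\vartheta_j$ and
$|\varphi(j+1)-\varphi(j)|\le\frac\pi2|\vartheta_{j+1}-\vartheta_j|$. Then
$\|\varphi'\|_{L^2}\lesssim d^s(q,1)$. For $y\in[j,j+1]$, the difference
$b=q-e^{i\varphi}$ satisfies
\[
\|b\|_y\lesssim D_q(j)+|\vartheta_{j+1}-\vartheta_j|+\|e^{i\varphi}-e^{i\varphi(y)}\|_y .
\]
Now (i) follows from \eqref{loc} and \eqref{Poinc}.

\smallbreak
\noindent\textbf{Step 2. Weak convergence.}
A bounded sequence $(p_n)$ is bounded in each norm $\|\cdot\|_y$, so a subsequence
converges to a distribution $p$. Along it, by the compactness of $\mathbb S^1$,
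\[
\min_\vartheta\|\vartheta p-q\|_y\le\liminf_n\min_\vartheta\|\vartheta p_n-q\|_y .
\]
Fatou's lemma gives the lower semicontinuity, and in particular $p\in\cX^s$. If
$d^s(q_n,q)\to0$, then by \eqref{loc} there are $\vartheta_n$ with
$\|\vartheta_nq_n-q\|_y\to0$ for $y=0$, and hence for all $y$. This proves (ii).

\smallbreak
\noindent\textbf{Step 3. Strong convergence.}
The distance from $c\in\C$ to $\mathbb S^1$ is at most $||c|^2-1|$. Therefore
\[
D_q(y)\le\tilde D_q(y):=\|q-R_\kappa q(y)\|_y+\|\sech\|_{H^s}\bigl||R_\kappa q(y)|^2-1\bigr|,
\]
and \eqref{Poinc} gives the inequality in (iii).

Let $q_n\wto q$ and assume \eqref{crit}. By \eqref{Poinc},
$\tilde D_{q_n}\to\tilde D_q$ in $L^2$. By \eqref{Poinc} for $u=q_n-q$ and the
pointwise convergence of $R_\kappa q_n$, the function $y\mapsto\|q_n-q\|_y$ tends to
zero locally in measure. Since
$\min_\vartheta\|\vartheta q_n-q\|_y\le\tilde D_{q_n}(y)+\tilde D_q(y)$, dominated
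convergence yields $d^s(q_n,q)\to0$.

Conversely, let $q_n\wto q$ and $d^s(q_n,q)\to0$. As $q\ne0$, the phases
$\vartheta_n$ of Step 2 tend to $1$. So $\|q_n-q\|_y\to0$ for every $y$. By
\eqref{point}, the two functions
\[
y\mapsto\|\sech(\cdot-y)(q_n-q)'\|_{H^{s-1}},\qquad
y\mapsto|R_\kappa q_n(y)|^2-|R_\kappa q(y)|^2
\]
tend to zero pointwise. By \eqref{point} applied to $q_n-\vartheta$ and
$q-\vartheta$, they are $O(D_{q_n}+D_q)$. The triangle inequality gives
$\|D_{q_n}-D_q\|_{L^2}\le d^s(q_n,q)$, so dominated convergence and \eqref{loc}
prove \eqref{crit}.

\smallbreak
\noindent\textbf{Step 4. Completeness and density.}
A Cauchy sequence has a weakly convergent subsequence, and by lower semicontinuity it
converges to that limit in $d^s$.

Let $q=e^{i\varphi}+b$. Choose $b_n\in C_0^\infty$ with $b_n\to b$ in $H^s$, and
real $\varphi_n\in C_0^\infty$ with $\varphi_n(0)=\varphi(0)$ and
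$\varphi_n'\to\varphi'$ in $L^2$. To find $\varphi_n'$, approximate $\varphi'$ by a
test function and correct its integral over each half-line by a long flat bump of
small $L^2$ norm. Then $q_n=e^{i\varphi_n}+b_n\in1+C_0^\infty$ tends to $q$ as a
distribution, and $q_n'\to q'$ in $H^{s-1}$. Moreover
\[
R_\kappa q_n-e^{i\varphi_n}=R_\kappa b_n-i\kappa^{-1}R_\kappa(\varphi_n'e^{i\varphi_n})
\]
converges in $H^{1/4}\subset L^2\cap L^4$, and $e^{i\varphi_n}\to e^{i\varphi}$
pointwise. Hence \eqref{crit} holds. By (iii), the sequence is bounded and
$d^s(q_n,q)\to0$.
\end{proof}

\appendix
\section{Failure of continuity for \texorpdfstring{$s\le-\frac12$}{s<=-1/2}}

We prove the second part of Theorem \ref{thm:gwp}. The mechanism is the transfer from
high to low frequencies known on the zero background, see \cite{CCT} and
\cite[Appendix A]{HKV}. We only have to check that the background is negligible at
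small scales.

Let $j=2$ for \eqref{GP} and $j=3$ for \eqref{mKdV}. The substitution
$q(t,x)=1+nv_n(n^jt,nx)$ leads to
\[
i\partial_tv_n+v_n''=2\bigl(v_n+\tfrac1n\bigr)\bigl(|v_n|^2+\tfrac2n\Re v_n\bigr),
\qquad\text{respectively}\qquad
\partial_tv_n+v_n'''=6\bigl|v_n+\tfrac1n\bigr|^2v_n' .
\]
Let $v$ be the Schwartz solution of the same equation with $\frac1n$ replaced by $0$.
We take $v_n(0)=v(0)=\varepsilon\psi$, where $\varepsilon>0$, $\psi\in C_0^\infty$ and
$\int\psi=0$. The usual energy estimates bound $v_n$ and $v$ in $H^2$ on an interval
$[0,t_*]$ independent of $n$. (For $j=3$ one integrates by parts, using that the
coefficient of $v_n'$ is real.) The $L^2$ estimate for the difference then gives
$\|v_n-v\|_{L^2}=O(1/n)$ on this interval.

The time derivative of $\int v\,dx$ is $-2i\int|v|^2v\,dx$, respectively
$6\int|v|^2v'\,dx$. For $j=2$ choose $\psi$ real with $\int\psi^3\ne0$. For $j=3$ choose
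$\psi=\chi+i(\chi^2)'$ with $\chi\ne0$ real and $\int\chi=0$, so that
$\Im\int|\psi|^2\psi'=-\|(\chi^2)'\|_{L^2}^2\ne0$. After decreasing $t_*$ we have
$c:=\int v(t_*,x)\,dx\ne0$. With $q_n=1+\varepsilon n\psi(n\cdot)$ and $t_n=n^{-j}t_*$,
\begin{equation}\label{delta}
S_{t_n}q_n=1+nv(t_*,n\cdot)+O_{L^2}(n^{-1/2})\longrightarrow1+c\,\delta_{x=0}
\end{equation}
as distributions.

Let $s<-\frac12$. Since $\hat\psi(0)=0$, \eqref{loc} and dominated convergence give
$d^s(q_n,1)\lesssim\varepsilon\|n\psi(n\cdot)\|_{H^s}\to0$. If $d^s(S_{t_n}q_n,1)$
tended to zero along a subsequence, then by \eqref{loc} the limit in \eqref{delta} would
be a constant, which it is not.

Let $s=-\frac12$. Then $d^s(q_n,1)\lesssim\varepsilon\|\psi\|_{\dot H^{-1/2}}$ uniformly
in $n$. On the other hand $d^s(S_{t_n}q_n,1)\to\infty$, because the Dirac mass is not in
$H^{-1/2}_{\rm loc}$. A diagonal sequence with $\varepsilon\to0$ completes the proof.
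\qed

\end{document}
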